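# Euler flows concentrated on an arbitrary skew-mean-curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khesin showed that the leading term of the self-induced velocity of a codimension-two vortex membrane in $\mathbb R^n$ is its skew mean curvature. We turn this instantaneous asymptotics into a theorem about exact solutions. For every $n\ge3$ and every smooth closed embedded skew-mean-curvature flow on a compact time interval, we construct continuous, energy-conserving weak solutions of the incompressible Euler equations whose vorticity is supported in a tube of radius $\varepsilon$ that follows the flow. No symmetry is assumed, and persistence of concentration is part of the conclusion. Conversely, the skew-mean-curvature flow is the only smooth motion that such tubes can have in the limit. For $n=3$ this proves the vortex filament conjecture in the class of continuous conservative weak solutions.

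## 1. Introduction

### Setting

Let $n\ge3$ and $m=n-2$. Let $M$ be a closed connected oriented $m$-manifold. A *membrane* is the image $P=F(M)$ of a smooth embedding $F:M\to\mathbb R^n$. We write $d\sigma$ or $\delta_P$ for its volume measure, $|P|$ for its volume, and $H$ for the trace of its second fundamental form. The skew matrix $J(y)$ vanishes on $T_yP$ and rotates the oriented normal plane by $\pi/2$. Thus $N=-J^2$ is the normal projection. The *skew-mean-curvature flow* is
$$\partial_tF=JH. \tag{1}$$
For $n=3$ it is the binormal flow.

The Biot–Savart field of $P$ is
$$v_P(x)=\int_PJ(y)K(x-y)\,d\sigma(y),\qquad K(z)=\frac{z}{|S^{n-1}|\,|z|^n}.$$
Fix a smooth mollifier $\rho(z)=\hat\rho(|z|^2)\ge0$ of integral one, compactly supported in the open ball $B_{1/2}$, and put $\rho_a=a^{-n}\rho(\cdot/a)$. We write the Euler equations on the time scale of localized induction:
$$\eta^{-1}\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0,\qquad \eta=\frac{4\pi}{|\log\varepsilon|}. \tag{2}$$

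### Previous results

Khesin [15] proved that the Biot–Savart integral on $P$, truncated at distance $\varepsilon$ and divided by $\log\varepsilon$, converges to a multiple of $JH$. He also proved that the similarly normalized energy converges to a multiple of $|P|$. This extended Da Rios' computation for $n=3$ and Shashikanth's [17] for $n=4$. These statements concern one instant of time and do not produce solutions of (2). The existence of Euler flows that follow a given solution of (1) is known, for $n=3$, as the vortex filament conjecture. The strongest results I know are the following.

* Jerrard and Seis [13] proved a conditional theorem for conservative weak solutions in $\mathbb R^3$. Suppose the energy excess is small and the vorticity *remains* $\varepsilon$-concentrated around a mildly regular curve of fixed length. Then that curve stays within $O(|\log\varepsilon|^{-1/2})$ of the binormal flow. They raise the possibility of constructing such solutions by convex integration, and caution that the regime may be too rigid.
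* Unconditional results exist under symmetry, for rings [7, 1] and for helices [2, 6]. In higher dimensions, products of spheres reduce to the lake equations [16], whose vortex dynamics is studied in [3].
* Gancedo, Hidalgo-Torné and Mengual [9] used convex integration to construct dissipative weak solutions starting from a circular filament. They name general filaments as a future goal.
* Del Pino, Juneman, Musso and Wei [5] recently proved the analogous conjecture for the Gross–Pitaevskii equation in $\mathbb R^3$. They note that the general constructive problem remains open for Euler.

For general membranes in dimension $n\ge4$, I know of no dynamical justification of (1) from (2), even a conditional one.

### New results

**Theorem 1.** *Let $n\ge3$, and let $F_0:[0,T]\times M\to\mathbb R^n$ be a smooth family of embeddings solving (1). For all sufficiently small $\varepsilon>0$ there is a smooth family of membranes $P_\varepsilon(t)=F_\varepsilon(t,M)$ with*
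$$F_\varepsilon(0)=F_0(0),\qquad \|F_\varepsilon-F_0\|_{C^l([0,T]\times M)}\le \frac{C_l}{|\log\varepsilon|}\quad\text{for every }l,$$
*and there is a continuous distributional solution $(u,p)$ of (2) on $[0,T]\times\mathbb R^n$, with $u\in C([0,T];L^2)$, having the following properties. Put*
$$a(t)=\varepsilon\,\big(|P_\varepsilon(0)|/|P_\varepsilon(t)|\big)^{1/2},\qquad v(t)=\rho_{a(t)}*v_{P_\varepsilon(t)}.$$

*(a) At distance at least $\varepsilon$ from $P_\varepsilon(t)$ one has $u(t)=v_{P_\varepsilon(t)}$. In particular, the vorticity is supported in the closed $\varepsilon$-tube, and the circulation around the tube is one.*

*(b) Everywhere, $|u-v|\le C(|\log\varepsilon|/\varepsilon)^{1/2}$. For comparison, $\max|v|$ is of order $1/\varepsilon$.*

*(c) The energy $\frac12\int|u(t)|^2$ is independent of $t$ and equals $\frac1{4\pi}|P_\varepsilon(0)|\,|\log\varepsilon|+O(1)$.*

*(d) On $P_\varepsilon(t)$,*
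$$\eta^{-1}N\partial_tF_\varepsilon=N(\rho_a*v)+\frac{1}{8\pi}JH+O(\varepsilon^2).$$

*All constants depend only on $F_0$ and $\rho$.*

Weak Euler solutions are very flexible, so one may ask whether thin tubes could be made to follow any motion. They cannot.

**Theorem 2.** *Let $F_\varepsilon\to F$ in $C^\infty([0,T]\times M)$ be families of embeddings. Let $u_\varepsilon\in L^\infty(0,T;L^2)$ be weak solutions of (2) with $|u_\varepsilon|\le C/\varepsilon$. Suppose that, for almost every $t$, the field $u_\varepsilon(t)$ is irrotational outside the closed $\varepsilon$-tube around $F_\varepsilon(t,M)$ and has circulation one around it. Then $N\partial_tF=JH$.*

By local existence for (1) [18], Theorem 1 applies to every initial membrane, for as long as its flow stays smooth and embedded. For $n=3$, parts (a)–(c) give the flat-norm concentration and the energy bound assumed in [13], around curves whose length is constant up to $O(\eta)$.

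**Scope.** The initial velocity in Theorem 1 is constructed together with the solution. Inside the tube the velocity is only shown to be continuous, and no uniqueness is asserted. The conjecture for *classical* solutions is not settled here.

### Method

Section 3 solves a nonlocal Hamiltonian law for the membrane, uniformly in $\varepsilon$. For curves, a closely related law is solved in [5] by Nash–Moser iteration, with the same rate of convergence. Our proof works in all dimensions. It uses reparametrization invariance and Kato's idea [14] of differentiating a Schrödinger equation in time.

Section 4 shows that $v$ solves (2) up to a stress that is supported in the tube and is much smaller there than $\varepsilon^{-2}$. Confining the stress to a tube is also the strategy of [9].

Section 5 removes the stress by convex integration, following De Lellis–Székelyhidi [4]. We use the transported phases of Isett [10], one-directional steps as in Isett–Vicol [12], and compactly supported stresses as in Isett–Oh [11]. The version we need is proved in full.

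## 2. The Biot–Savart field

Estimates in this section are uniform over families of embeddings that are bounded in $C^\infty$ and have a uniform tubular radius.

Write $\omega(u)=Du-Du^T$, where $(Du)_{ij}=\partial_ju_i$. For divergence-free $u$,
$$\operatorname{div}(u\otimes u)=\omega(u)u+\tfrac12\nabla|u|^2. \tag{3}$$
The matrix $J\delta_P$ represents the closed 2-form dual to $P$. Hence $\operatorname{div}v_P=0$ and $\omega(v_P)=J\delta_P$. By Stokes' theorem, $\int_PJ\,d\sigma=0$. If $P$ moves with velocity $f$, Cartan's formula gives
$$\partial_t(J\delta_P)=-\omega(Jf\delta_P),\qquad \partial_tv_P=-\mathbb P(Jf\delta_P), \tag{4}$$
where $\mathbb P$ is the Leray projection.

For a cutoff $\chi$ and $x\in P$, put
$$V_\chi(x)=\int_P\chi(|x-y|)J(y)K(x-y)\,d\sigma(y).$$
For a smooth radial function $G$ with $\nabla G=-\chi(|z|)K$, put
$$\mathcal E_G(P)=\tfrac14\iint_{P\times P}G(x-y)\,J(x):J(y)\,d\sigma\,d\sigma .$$
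By (4) and the first variation formula for volume,
$$D\mathcal E_G[f]=\int_PJV_\chi\cdot f\,d\sigma,\qquad D|P|[f]=-\int_PH\cdot f\,d\sigma=\int_PJ(JH)\cdot f\,d\sigma. \tag{5}$$

We use two cutoffs. The first is $\chi_1(r)=\int_{B_r}\rho*\rho$. By Newton's theorem, $\rho_a*\rho_a*v_P=V_{\chi_1(\cdot/a)}$ on $P$. The second depends on an integer $q$. It is a smooth function $\chi_2$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, with
$$\int_0^\infty(1-\chi_2(r))\,r^{j-1}dr=0,\qquad 1\le j\le q.$$
It exists because the powers of $r$ are linearly independent on $(1,2)$.

**Lemma 3.** *As $\ell\to0$, for $i=1,2$,*
$$V_{\chi_i(\cdot/\ell)}=\frac{|\log\ell|}{4\pi}JH+O(1). \tag{6}$$
*This holds in every $C^l$ norm, including derivatives in time if $P$ moves smoothly. Moreover, with $c_1=\int_0^\infty(\chi_1-\chi_2)\,dr/r$,*
$$\rho_a*\rho_a*v_P=V_{\chi_2(\cdot/\ell)}+\frac{\log(\ell/a)+c_1}{4\pi}JH+O(a^2+\ell^{q+1})\quad\text{on }P. \tag{7}$$

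*Proof.* Near $x$, write $P$ as a graph $y=x+s+\gamma(s)$ over $s\in T_xP$, with $d\sigma=j(s)\,ds$. Put $s=\lambda\theta$ with $|\theta|=1$. The function $r=\lambda(1+|\gamma(\lambda\theta)/\lambda|^2)^{1/2}$ is a smooth change of variable near $\lambda=0$, and $|r|=|x-y|$. For $\chi$ supported near zero we get
$$V_\chi(x)=\int_0^\infty\chi(r)A(x,r)\frac{dr}r,$$
where
$$A(x,r)=\frac1{|S^{n-1}|}\int_{S^{m-1}}\frac{J(y)(x-y)}{r^2}\Big(\frac\lambda r\Big)^{m-1}\frac{\partial\lambda}{\partial r}\,j\,d\theta .$$
The matrix $J(y)$ annihilates the tangent vector $s+D\gamma(s)s$. Therefore
$$J(y)(x-y)=J(y)\big(D\gamma(s)s-\gamma(s)\big)=\tfrac12J(x)\,\mathrm{II}(s,s)+O(|s|^3).$$
It follows that $A$ is smooth across $r=0$, and
$$A(x,0)=\frac{|S^{m-1}|}{2m|S^{m+1}|}JH=\frac{JH}{4\pi}.$$
The substitution $(\lambda,\theta)\mapsto(-\lambda,-\theta)$ shows that $A$ is even in $r$.

The part of $P$ far from $x$ contributes a smooth term independent of $\ell$, so (6) follows. For (7), integrate $A/r$ against
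$$\chi_1(r/a)-\chi_2(r/\ell)=(1-\chi_2(r/\ell))-(1-\chi_1(r/a)).$$
The constant $A(x,0)$ gives the logarithmic term. The remainder $A(x,r)-A(x,0)$ contributes $O(\ell^{q+1})$ to the first part, by the moment conditions. It contributes $O(a^2)$ to the second part, by evenness. ∎

Let $\Gamma(r)=\int_{|Nz|<r}\rho$, and define the smooth function $h$ by $h(r^2)=\Gamma(r)/(2\pi r^2)$. Then
$$\int\rho(z)\,h(|Nz|^2)\,|Nz|^2dz=\frac1{2\pi}\int\Gamma\,d\Gamma=\frac1{4\pi}. \tag{8}$$

**Lemma 4.** *Let $v=\rho_a*v_P$. Then $|v|\le C/a$. For $y\in P$ and $|z|\le a$, with $J$ and $N$ taken at $y$,*
$$v(y+z)=a^{-2}h(|Nz|^2/a^2)\,Jz+e_y(z),$$
*where $|e_y(z)|\le C|\log a|$ and $|e_y(z)-e_y(-z)|\le Ca|\log a|$.*

*Proof.* The kernel $K_a=\rho_a*K$ is odd and satisfies $|\nabla^iK_a(z)|\le C(a+|z|)^{-m-1-i}$. This gives the first bound.

Use graph coordinates at $y$, for $|s|<r_0$. Write $J\,d\sigma=(J+J_1(s)+O(|s|^2))\,ds$ and $\gamma=\gamma_2+O(|s|^3)$, with $J_1$ linear and $\gamma_2$ quadratic. The integrand defining $v(y+z)$ is
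$$JK_a(z-s)+\big[J_1(s)K_a(z-s)-J\,DK_a(z-s)\gamma_2(s)\big]+E(z,s),$$
where $|\nabla_z^iE|\le C(a+|s|)^{1-m-i}$ for $i=0,1$.

The integral of the first term over the whole tangent plane is the stated planar vortex. The bracket is $O((a+|s|)^{-m})$ and is invariant under $(z,s)\mapsto(-z,-s)$. Its integral is therefore even in $z$ and is $O(|\log a|)$. The integral of $E$ is bounded and has gradient $O(|\log a|)$. The remaining parts of $P$ and of the tangent plane contribute terms bounded in $C^1$. ∎

## 3. The motion of the membrane

Let $\delta\in(0,\frac12)$, to be fixed below. Put $\ell=\varepsilon^\delta$ and $q=\lceil2/\delta\rceil$. Let $G$ be the radial function vanishing at infinity with $\nabla G=-\chi_2(|z|/\ell)K$. For a membrane of volume $s$, set $a_s=\varepsilon(|F_0(0,M)|/s)^{1/2}$. Choose $\Theta$ with
$$\Theta'(s)=\frac{\log(\ell/a_s)+c_1}{4\pi}+\frac1{8\pi},$$
and define
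$$\mathcal H(F)=\eta\big(\Theta(|P|)+\mathcal E_G(P)\big),\qquad W(F)=\eta\big(\Theta'(|P|)JH+V_{\chi_2(\cdot/\ell)}\big).$$
By (5), $D\mathcal H(F)[f]=\int_PJW\cdot f\,d\sigma$.

**Proposition 5.** *There is $\delta>0$, depending only on $F_0$, such that for small $\varepsilon$ the equation*
$$J\partial_tF=JW(F),\qquad F(0)=F_0(0), \tag{9}$$
*has a smooth solution on $[0,T]$ with $\|F-F_0\|_{C^l([0,T]\times M)}\le C_l\eta$ for every $l$.*

*Proof.* Since $JH\perp H$, the volume form $\mu$ induced on $M$ by $F_0(t)$ does not depend on $t$. Choose finitely many $\mu$-divergence-free vector fields $X_i$ that span every tangent space. The operator $\Lambda=1-\sum X_i^2$ is elliptic and self-adjoint. Put $\|f\|_s=\|\Lambda^{s/2}f\|_{L^2(\mu)}$.

The normal Euler class of an embedded closed oriented submanifold of $\mathbb R^n$ vanishes. Hence $F_0$ has a smooth positive orthonormal normal frame $\nu=(\nu_1,\nu_2)$. We seek $F=F_0+\nu w$ with $w(t):M\to\mathbb R^2$.

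**Step 1: multilinear bounds.** For $F$ in a small fixed $C^1$-neighbourhood of the maps $F_0(t)$, and for $j\ge2$, we claim
$$\eta\,|D^j\mathcal E_G(F)[f_1,\dots,f_j]|\le(C_j\delta+C_{j,\delta}\eta)\,\|f_1\|_1\|f_2\|_1\prod_{i>2}\|f_i\|_{C^1}, \tag{10}$$
with $C_j$ independent of $\delta$.

The integrand of $\mathcal E_G$ with respect to $\mu\otimes\mu$ is $G(F(x)-F(y))$ times a polynomial in $dF(x)$ and $dF(y)$. The distance $|F(x)-F(y)|$ is comparable to $d=\operatorname{dist}_M(x,y)$. For $i\le j$,
$$|z|^i|\nabla^iG(z)|\le\kappa(|z|),\qquad \kappa(r)=C_j(\ell+r)^{-m}+C_{j,\delta}\,\ell(\ell+r)^{-m-1}.$$
So the $j$-th derivative of the integrand is bounded by
$$C\kappa(d)\prod_{i=1}^j\Big(|df_i(x)|+|df_i(y)|+\frac{|f_i(x)-f_i(y)|}{d}\Big).$$
Bound the factors with $i>2$ by $C^1$ norms, and apply Cauchy–Schwarz to the other two. Near the diagonal, use $\|f(\cdot+s)-f\|_{L^2}\le|s|\,\|\nabla f\|_{L^2}$ in charts. Since $\int_0^{C}\kappa(r)r^{m-1}dr\le C_j\delta|\log\varepsilon|+C_{j,\delta}$, this proves (10).

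The volume is the integral of a smooth function of $dF$. Also $\eta\Theta'=1-\delta+O(\eta)$, and $\eta\Theta^{(i)}=O(\eta)$ for $i\ge2$. Hence $D^j\mathcal H$ satisfies the bound in (10) with a constant independent of $\varepsilon$. Define $\mathcal G$ by $D\mathcal H(F)[f]=\int_M\mathcal G(F)\cdot f\,d\mu$. By duality, for $j\ge1$,
$$\|D^j\mathcal G(F)[f_1,\dots,f_j]\|_{-1}\le C\|f_1\|_1\prod_{i>1}\|f_i\|_{C^1}. \tag{11}$$

Put $L=\nu^TD\mathcal G(F)\nu$, a symmetric operator. The second variation of volume at $F_0$ in the normal direction $\nu\zeta$ is at least $c\|\zeta\|_1^2-C\|\zeta\|_0^2$. Fix $\delta$ so small that, for small $\varepsilon$, the nonlocal term (10) with $j=2$ is absorbed by this lower bound. The bound on $D^3\mathcal H$ then gives constants $c_0,c>0$ such that
$$\langle L\zeta,\zeta\rangle\ge c\|\zeta\|_1^2-C\|\zeta\|_0^2\qquad\text{if }\|w\|_{C^1}\le c_0. \tag{12}$$

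**Step 2: the equation for $w$.** Let $\Phi(t,x,w)=F_0+\nu w$. Let $b(t,x,w)$ be its Jacobian relative to $\mu\wedge dw$, so that $b(t,x,0)=1$. Define $(Y,Z)\in TM\times\mathbb R^2$ by $\partial_t\Phi=D_{x,w}\Phi\,(Y,Z)$. Then
$$\partial_tF=dF(Y)+\nu(\partial_tw-Y\cdot\nabla w+Z).$$
Both sides of (9) are normal to $P$, so it suffices to test (9) against $\nu_1$ and $\nu_2$. Use the identity $(Jf\cdot g)\,d\sigma=\det(dF,f,g)$, and let $J_0$ be the rotation of $\mathbb R^2$ by $\pi/2$. Equation (9) becomes
$$\mathcal M(w)=\mathcal N(w)+r, \tag{13}$$
where
$$\mathcal M(w)=bJ_0(\partial_tw-Y\cdot\nabla w+Z)-J_0Z|_{w=0},$$
$$\mathcal N(w)=\nu^T\big(\mathcal G(F_0+\nu w)-\mathcal G(F_0)\big),\qquad r=\nu^TJ\big(W(F_0)-JH\big).$$
By (6), $r=O(\eta)$ in every $C^l([0,T]\times M)$.

Let $\Pi$ be a finite-rank spectral projection of $\Lambda$. Consider the Galerkin system
$$\Pi(\mathcal M(w)-\mathcal N(w)-r)=0,\qquad w=\Pi w,\qquad w(0)=0.$$
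It is a smooth ODE while $w$ is small, because $\Pi b\Pi$ is positive. The estimates below are independent of $\Pi$ and $\varepsilon$.

**Step 3: differentiating the equation.** Give $\partial_t$ weight two and each $X_i$ weight one. Let $\partial^\alpha$ denote a word in these operators. Put $w_j=\partial_t^jw$ and
$$S_k=\sum_{j=0}^k\|w_j\|_{2k+1-2j},\qquad S_k'=\sum_{j=0}^k\|w_j\|_{2k-2j}.$$
Fix $k\ge m+4$, and assume the following on some interval $[0,T_1]$.

> $(A_k)$ We have $\|w\|_{C^1}\le c_0$, and the derivatives of $w$ of weight at most $k+1$ are bounded in $C^1$ by a fixed constant.

The flow $\varphi$ of $X_i$ preserves $\mu$, and $\mathcal H$ is invariant under reparametrization. Thus $\mathcal G(F\circ\varphi)=\mathcal G(F)\circ\varphi$. Differentiating this identity shows that $X_i$ obeys the same chain rule as $\partial_t$:
$$X_i\big(D^j\mathcal G[f_1,\dots,f_j]\big)=D^{j+1}\mathcal G[X_iF,f_1,\dots,f_j]+\sum_{l}D^j\mathcal G[f_1,\dots,X_if_l,\dots,f_j].$$
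Consequently, for a nonempty word $\alpha$,
$$\partial^\alpha\mathcal N(w)=L\partial^\alpha w+\Xi_\alpha .$$
Here $\Xi_\alpha$ is a finite sum of terms $(\partial^{\alpha_0}\nu)^TD^j\mathcal G(F_0+\theta\nu w)[g_1,\dots,g_j]$, either with $\theta=1$ or integrated over $\theta\in[0,1]$. Each $g_i$ is either a fixed smooth function, or a fixed smooth matrix times $\partial^{\beta_i}w$. The $\beta_i$ are disjoint proper subwords of $\alpha$, possibly empty. At least one argument contains $w$: a term without such an argument is paired with the corresponding term for $F_0$, using the fundamental theorem of calculus in $\theta$.

Apply (11), placing the derivative of $w$ of highest weight in $H^1$. If the total weight is at most $2k+2$, the other derivatives are controlled by $(A_k)$. We obtain
$$\|\Xi_\alpha\|_{-1}\le CS_k'\quad\text{if }\alpha\text{ has weight}\le2k,\qquad \|\Xi_{\partial_t^k}\|_1=\|\Lambda\Xi_{\partial_t^k}\|_{-1}\le CS_k. \tag{14}$$
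For the second bound, apply the chain rule twice more. Each resulting derivative of $w$ contains at most $k-1$ time derivatives and two space derivatives. The first bound also holds for the empty word, with $\Xi=\mathcal N(w)-Lw$.

The ordinary product rule applies to the local operator $\mathcal M$. Put the factor of highest weight in $L^2$ and the others in $L^\infty$. With $B=bY$ evaluated along $w$, this gives
$$\|\partial_t^j\mathcal M\|_{2k-2j-1}\le C\big(\|w_{j+1}\|_{2k-2j-1}+S_k'\big),\qquad j<k, \tag{15}$$
$$\|\partial_t^k\mathcal M-bJ_0\partial_tw_k+J_0B\cdot\nabla w_k\|_1\le CS_k. \tag{16}$$

**Step 4: an elliptic estimate.** For $j<k$, apply $\Lambda^{k-j}\partial_t^j$ to the Galerkin system and test with $\Lambda^{k-j}w_j$. By (12), (14) and (15),
$$\|w_j\|_{2k-2j+1}\le C\big(\|w_{j+1}\|_{2k-2j-1}+S_k'+\eta\big).$$
Use this for $j=k-1,\dots,0$, and absorb $S'_k$ by interpolation. The result is
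$$S_k\le C\Big(\|w_k\|_1+\sum_{j<k}\|w_j\|_0+\eta\Big). \tag{17}$$

**Step 5: an energy estimate.** The operator $\tilde L=L+J_0(B\cdot\nabla+\frac12\operatorname{div}B)$ is symmetric and satisfies (12) with new constants. By (14) and (16),
$$\Pi\big(bJ_0\partial_tw_k-\tilde Lw_k-\Xi\big)=0,\qquad\|\Xi\|_1\le C(S_k+\eta). \tag{18}$$
After decreasing $c_0$, independently of $k$, multiplication by $b-1$ has norm at most $\frac12$ on $H^{-1}$. Hence $\|\partial_tw_k\|_{-1}\le C(S_k+\eta)$.

Test (18) with $\partial_tw_k$. The first term vanishes because $J_0$ is skew, so
$$|\langle\tilde Lw_k,\partial_tw_k\rangle|=|\langle\Xi,\partial_tw_k\rangle|\le C(S_k+\eta)^2.$$
By (11), we also have $|\langle(\partial_t\tilde L)w_k,w_k\rangle|\le C\|w_k\|_1^2$. For a large constant $C_*$, set
$$E_k=\langle\tilde Lw_k,w_k\rangle+C_*\sum_{j\le k}\|w_j\|_0^2+\eta^2.$$
By (17), $E_k$ is comparable to $(S_k+\eta)^2$. The preceding bounds give $E_k'\le CE_k$.

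At $t=0$ we have $w=0$ and $b=1$. The equation, differentiated $j$ times, expresses $J_0w_{j+1}(0)$ as $\Pi\partial_t^jr$ plus the projection of terms that each contain one of $w_0(0),\dots,w_j(0)$. By induction and Step 3, $w_j(0)=O(\eta)$ in every Sobolev norm. Gronwall's inequality now shows that $(A_k)$ implies $S_k\le C_k\eta$ on $[0,T_1]$.

For $k=m+4$ and small $\varepsilon$, the bound $S_k\le\eta^{1/2}$ implies $(A_k)$. By continuity, the Galerkin solution exists on $[0,T]$ and satisfies $S_{m+4}\le C\eta$. For larger $k$, the bound on $S_{k-1}$ implies $(A_k)$ by Sobolev embedding. Thus $S_k\le C_k\eta$ for all $k$, with no further restriction on $\varepsilon$. Let $\Pi\to I$ and apply Arzelà–Ascoli to obtain a smooth solution of (13). ∎

From now on, $F=F_\varepsilon$ is this solution and $P=P_\varepsilon(t)$. Take $a$ and $v$ as in Theorem 1. Since $\ell^{q+1}\le\varepsilon^2$, equations (7) and (9) give part (d). Equivalently, with $V=\eta^{-1}\partial_tF$,
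$$J(\rho_a*v-V)=\frac{H}{8\pi}+O(\varepsilon^2). \tag{19}$$
Since $F_0$ preserves volume, $a=\varepsilon(1+O(\eta))$ and $\beta:=\eta^{-1}a'/a=O(1)$.

Call a vector field *rigid* if it has the form $\phi(x)=c+Sx$ with $S$ skew. The Euclidean invariance of $\mathcal H$ gives the exact identity
$$\int_PJV\cdot\phi\,d\sigma=0\qquad\text{for every rigid }\phi. \tag{20}$$

## 4. A small stress supported in the tube

We use Bogovskiĭ's operator [8, §III.3]. On a ball $B$, it maps each $f\in C_c^\infty(B)$ of mean zero linearly to a field in $C_c^\infty(B)$ with divergence $f$. It is bounded from $W^{k,s}$ to $W^{k+1,s}$ for $k\ge0$ and $1<s<\infty$. The support of the field lies in the convex hull of $\operatorname{supp}f$ and a fixed compact subset of $B$.

We also use an algebraic identity. If $b_{ijk}=-b_{jik}$, then
$$\partial_j\partial_kb_{ijk}=\partial_j\big[\partial_k(b_{ikj}+b_{jki})\big], \tag{21}$$
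and the bracket is symmetric in $i,j$.

**Lemma 6.** *There is a linear operator $\mathcal R$ that sends each $g\in C_c^\infty(B;\mathbb R^n)$ orthogonal to rigid fields to a symmetric matrix $\mathcal Rg\in C_c^\infty(B)$, with*
$$\operatorname{div}\mathcal Rg=g,\qquad\|\mathcal Rg\|_{W^{1,s}}\le C\|g\|_{L^s}.$$
*It preserves smooth dependence on parameters. On a ball of radius $r$, it can be chosen so that $\|\mathcal Rg\|_\infty\le Cr\|g\|_\infty$.*

*Proof.* Write $g_i=\partial_jA_{ij}$. By orthogonality to rotations, the skew part of $A$ has mean zero. It therefore equals $\partial_kb_{ijk}$, with $b$ skew in $i,j$. Take $\mathcal Rg$ to be the symmetric part of $A$ plus the bracket in (21). The last assertion follows by taking $s>n$ and scaling. ∎

**Proposition 7.** *Let $U=\{(t,x):\operatorname{dist}(x,P_\varepsilon(t))<\varepsilon\}$. There are a smooth function $p$ and a smooth symmetric matrix field $R$ such that*
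$$\eta^{-1}\partial_tv+\operatorname{div}(v\otimes v+R)+\nabla p=0.$$
*The matrix $R$ is positive definite in $U$, vanishes outside $U$, and satisfies $|R|\le C|\log\varepsilon|/\varepsilon$. The quantity $\int(|v|^2+\operatorname{tr}R)\,dx$ is independent of $t$.*

*Proof.* **Step 1: the residual force.** Newton's theorem gives $\partial_aK_a(z)=-\rho_a(z)z/a$. Together with (4), this yields
$$\eta^{-1}\partial_tv=-\mathbb P\,\rho_a*(JV\delta_P)-\beta\int_P\rho_a(x-y)J(y)(x-y)\,d\sigma(y). \tag{22}$$
By (3), the field $\eta^{-1}\partial_tv+\operatorname{div}(v\otimes v)$ equals, up to a smooth gradient,
$$\mathcal F(x)=\int_P\rho_a(x-y)\,J(y)\big(v(x)-V(y)-\beta(x-y)\big)\,d\sigma(y).$$
Each of the three terms is orthogonal to rigid fields. The first is $\omega(v)v$, which is the divergence of a symmetric matrix decaying like $|x|^{2-2n}$. For the second, use (20). For the third, use $\int_PJ\,d\sigma=0$.

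**Step 2: the pressure in the core.** Put
$$\Psi_y(z)=\tfrac12\int_0^\infty\hat\rho(|z|^2+\lambda)\,h(|N(y)z|^2+\lambda)\,d\lambda,\qquad\psi_y=a^{-n}\Psi_y(\cdot/a).$$
The function $\Psi_y$ is smooth, even, and compactly supported in $B_{1/2}$. It satisfies $N\nabla\Psi_y=-\rho\,h(|Nz|^2)Nz$. By (8),
$$\int\Psi_y=-\tfrac12\int Nz\cdot\nabla\Psi_y=\frac1{8\pi}.$$

The planar vortex of Lemma 4 contributes exactly $\int_PN(y)\nabla\psi_y(x-y)\,d\sigma(y)$ to $\mathcal F$. Write $N=I-(I-N)$. The part with $I$ is the gradient of a compactly supported function. For the other part, apply the identity $\int_P\nabla^Pf\,d\sigma=-\int_PfH\,d\sigma$ to $f(y)=\psi_y(x-y)$. After subtracting the gradient, the force becomes
$$\tilde{\mathcal F}(x)=\int_Pg_y(x-y)\,d\sigma(y),$$
$$g_y(z)=\rho_a(z)J(y)\big(e_y(z)-V(y)-\beta z\big)-\psi_y(z)H(y)-\nabla_y^P\psi_y(z),$$
where the last derivative is taken at fixed $z$. The force $\tilde{\mathcal F}$ is still orthogonal to rigid fields.

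By Lemma 4, $|g_y|\le C|\log\varepsilon|\,\varepsilon^{-n}$. By (19),
$$f(y):=\int g_y\,dz=J(\rho_a*v-V)-\frac H{8\pi}=O(\varepsilon^2).$$
Only the odd part of $g_y$ contributes to its first moment, so Lemma 4 also gives
$$Q(y):=\int g_y\otimes z\,dz=O(\varepsilon^2|\log\varepsilon|).$$

**Step 3: writing the force as a divergence.** The kernel $g'_y=g_y-f(y)\rho_a+Q(y)\nabla\rho_a$ has vanishing moments of orders zero and one. Lemma 6 on $B_{a/2}$ gives $|\mathcal Rg'_y|\le C|\log\varepsilon|\,\varepsilon^{1-n}$. A ball of radius $a$ meets $P$ in volume $O(\varepsilon^{n-2})$. Hence
$$R_1(x)=\int_P(\mathcal Rg'_y)(x-y)\,d\sigma(y)=O(|\log\varepsilon|/\varepsilon).$$

What remains is $\tilde{\mathcal F}-\operatorname{div}R_1=\rho_a*(f\delta_P-\operatorname{div}(Q\delta_P))$. Radial mollification preserves affine functions, so the distribution in parentheses annihilates rigid fields. In particular $\int_Pf\,d\sigma=0$.

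If $\varphi$ has mean zero on $P$, the tangent field $X=\nabla^P\Delta_P^{-1}\varphi$ satisfies $\operatorname{div}(X\delta_P)=\varphi\delta_P$ and $\|X\|_\infty\le C\|\varphi\|_\infty$. Apply this to the components of $f$. We get
$$f\delta_P-\operatorname{div}(Q\delta_P)=\operatorname{div}(A\delta_P),\qquad A=O(\varepsilon^2|\log\varepsilon|).$$
The skew part of $A$ has mean zero on $P$. In the same way, the skew part of $A\delta_P$ equals $\partial_k(b_{ijk}\delta_P)$ with $b=O(\varepsilon^2|\log\varepsilon|)$. Put
$$(R_2)_{ij}=\rho_a*\Big(\tfrac12(A_{ij}+A_{ji})\delta_P+\partial_k\big((b_{ikj}+b_{jki})\delta_P\big)\Big).$$
Then $|R_2|\le C\varepsilon^{-3}\cdot\varepsilon^2|\log\varepsilon|$. By (21), $\tilde{\mathcal F}=\operatorname{div}(R_1+R_2)$. Thus $R_0=-R_1-R_2$ satisfies the required equation and size bound. It is supported within distance $a/2$ of $P$.

**Step 4: energy and positivity.** Pair (22) with $\eta v$:
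$$\frac12\frac d{dt}\int|v|^2=\int_PJ(\rho_a*v)\cdot\partial_tF\,d\sigma-\frac{a'}a\int_P\!\int\rho_a(z)\,Jz\cdot v(y+z)\,dz\,d\sigma .$$
By (19) and (5), the first term is $-\frac1{8\pi}\frac d{dt}|P|+O(\varepsilon^2)$. By Lemma 4 and (8), the second is $-\frac{a'}{a}\frac{|P|}{4\pi}+O(\varepsilon^2)$. The main terms cancel because $a^2|P|$ is constant. So $\int|v|^2$ varies by $O(\varepsilon^2)$ on $[0,T]$.

Choose a smooth function $0\le\zeta\le1$ that is positive exactly in $U$ and equals one within distance $3\varepsilon/4$ of $P$. Put $R=R_0+\lambda(t)\zeta I$, where $\lambda(t)$ is determined by
$$\int(|v|^2+\operatorname{tr}R)\,dx=\int|v(0)|^2dx+C_*\varepsilon|\log\varepsilon|.$$
The integral $\int\zeta\,dx$ is comparable to $\varepsilon^2$, and $\int|R_0|\,dx\le C\varepsilon|\log\varepsilon|$. For a large fixed $C_*$, it follows that $\sup|R_0|<\lambda(t)\le C|\log\varepsilon|/\varepsilon$. Subtracting $\lambda\zeta$ from the pressure completes the proof. ∎

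## 5. Removing the stress

In this section $\varepsilon$ is fixed, and we rescale time to remove $\eta$. A *subsolution* is a smooth triple $(v,p,R)$ on $[0,T]\times\mathbb R^n$, with $R$ symmetric, such that
$$\partial_tv+\operatorname{div}(v\otimes v+R)+\nabla p=0,\qquad\operatorname{div}v=0.$$
We require $v(t)\in L^2$, that $v$ and its derivatives be bounded, and that $R$ have compact support. The *total energy* of a subsolution is the function $t\mapsto\int(|v|^2+\operatorname{tr}R)\,dx$. Matrix norms are operator norms.

**Lemma 8.** *Let $(v,p,R)$ be a subsolution. Let $\mathcal C$ be the product of a relatively open interval of $[0,T]$ and a ball $B$. Let $\alpha\in C_c^\infty(\mathcal C)$, let $e$ be a unit vector, and let $\gamma>0$. There is a subsolution $(v',p',R')$ with the same total energy, equal to $(v,p,R)$ outside a compact subset of $\mathcal C$, such that*
$$|v'-v|\le2|\alpha|+\gamma,\qquad|p'-p|\le\gamma,\qquad|R'-R+\alpha^2e\otimes e|\le\gamma .$$

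*Proof.* We choose a small $\tau$ dividing $T$, and then a large $\lambda$. Take smooth functions $\chi_j(t)$, supported in $|t-j\tau|<\tau$, with $\sum\chi_j^2=1$ on $[0,T]$. Fix a unit vector $\xi\perp e$. Solve
$$(\partial_t+v\cdot\nabla)\theta_j=0,\qquad\theta_j(j\tau,x)=\kappa_j\,\xi\cdot x,$$
where $\kappa_j=1$ for even $j$ and $\kappa_j=2$ for odd $j$. On $\operatorname{supp}\chi_j$ we have $\nabla\theta_j=\kappa_j\xi+O(\tau)$.

Consider the phases $\theta_j$, $2\theta_j$ and $\theta_j\pm\theta_{j+1}$ on the supports of the corresponding cutoffs. Each has gradient within $O(\tau)$ of a nonzero integer multiple of $\xi$. For such a phase $\theta$, let $e_\theta$ be the orthogonal projection of $e$ onto $(\nabla\theta)^\perp$. Then $e_\theta=e+O(\tau)$.

Fix $\varphi\in C_c^\infty(B)$ of integral one. Define
$$\Omega=\frac{\sqrt2\,\alpha}{\lambda}\sum_j\chi_j\,\frac{e\otimes\nabla\theta_j-\nabla\theta_j\otimes e}{|\nabla\theta_j|^2}\sin\lambda\theta_j,\qquad w=\operatorname{div}\Big(\Omega-\varphi\int\Omega\,dx\Big).$$
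The field $w$ is divergence-free, and its moments of orders zero and one vanish. By nonstationary phase, $\int\Omega\,dx$ and its time derivatives decay faster than any power of $\lambda$. Up to this negligible term,
$$w=\sum_j\big(\sqrt2\,\alpha\chi_je_{\theta_j}\cos\lambda\theta_j+\lambda^{-1}c_j\sin\lambda\theta_j\big),$$
with smooth $c_j$ independent of $\lambda$. At most two cutoffs overlap, so $|w|\le2|\alpha|+C_\tau/\lambda$.

Expanding the product gives
$$w\otimes w=\alpha^2e\otimes e+S+E,\qquad S=\sum_\theta s_\theta\,e_\theta\otimes e_\theta\cos\lambda\theta,\qquad|E|\le C\tau+C_\tau/\lambda .$$
The sum runs over $\theta=2\theta_j$, with $s_\theta=\alpha^2\chi_j^2$, and over $\theta=\theta_j\pm\theta_{j+1}$, with $s_\theta=2\alpha^2\chi_j\chi_{j+1}$. Put
$$g=\partial_tw+\operatorname{div}(v\otimes w+w\otimes v+S).$$
This field is compactly supported in $\mathcal C$ and is orthogonal to rigid fields at each time.

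No term of order $\lambda$ occurs in $g$, because the phases are transported by $v$ and $e_\theta\cdot\nabla\theta=0$. Up to $O(\lambda^{-1})$, the field $g$ is a finite sum of fixed smooth amplitudes times $\cos\lambda\theta$. So $g$ is bounded and tends weakly to zero as $\lambda\to\infty$, uniformly in $t$. For $s>n$, the embedding $W^{1,s}(B)\subset C(\bar B)$ is compact. Therefore $\mathcal Rg\to0$ uniformly in $(t,x)$. It follows that
$$D(t):=\int(2v\cdot w+\operatorname{tr}S-\operatorname{tr}\mathcal Rg)\,dx\to0$$
uniformly as well. Set
$$v'=v+w,\qquad p'=p+\tfrac1nD\varphi,\qquad R'=R-\alpha^2e\otimes e-E-\mathcal Rg-\tfrac1nD\varphi I.$$
Direct substitution shows that this is a subsolution with the same total energy. The estimates hold for small $\tau$ and large $\lambda$. ∎

**Proposition 9.** *Let $U\subset[0,T]\times\mathbb R^n$ be bounded and relatively open. Let $(v,p,R)$ be a subsolution with $R>0$ in $U$ and $R=0$ outside $U$. Then there is a continuous weak Euler solution $u$, with continuous pressure, such that $u=v$ outside $U$ and*
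$$|u-v|\le C_n(\sup|R|)^{1/2},\qquad\int|u|^2dx=\int(|v|^2+\operatorname{tr}R)\,dx\quad\text{for every }t.$$

*Proof.* Let $\varrho=\sup|R|$. Choose $\zeta\in C_c^\infty(U)$ with $0\le\zeta\le1$ and $\zeta=1$ on the compact set $\{|R|\ge\varrho/2\}$. Take a fine smooth partition $\sum\varphi_l^2=1$ near $\operatorname{supp}\zeta$, subordinate to finitely many small cylinders. Choose the cylinders inside a fixed compact set $U'\subset U$, with overlap bounded in terms of $n$.

At a point of the $l$-th cylinder, diagonalize $R=\sum_i\lambda_{li}\,e_{li}\otimes e_{li}$. Put $\alpha_{li}=\zeta\varphi_l(\lambda_{li}/2)^{1/2}$. For a sufficiently fine partition, $\sum\alpha_{li}^2e_{li}\otimes e_{li}$ is as close to $\zeta^2R/2$ as we wish.

Apply Lemma 8 successively to the finitely many pairs $(\alpha_{li},e_{li})$, with $\gamma$ very small. The resulting stress $R'$ equals $(1-\zeta^2/2)R$ plus an arbitrarily small error supported in $U'$. Since $R$ is uniformly positive on $U'$, we can arrange that $R'>0$ in $U$ and
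$$\sup|R'|\le\tfrac34\varrho,\qquad|v'-v|\le C_n\varrho^{1/2},\qquad|p'-p|\le\varrho .$$
The total energy is unchanged, and nothing changes outside $U$.

Iterate this construction. The velocities and pressures converge uniformly, and the stresses tend uniformly to zero. The limit has the stated properties. ∎

**Proof of Theorem 1.** Proposition 5 provides $F_\varepsilon$, and part (d) was proved after it. Apply Proposition 9 to the subsolution of Proposition 7. This gives a continuous solution $u$, part (b), and conservation of energy. Since $u-v$ is continuous with compact support, $u\in C([0,T];L^2)$.

The field $v_P$ is harmonic off $P$ and $\rho$ is radial. Hence $u=v=v_P$ outside $U$, which is part (a).

Finally, $\frac12\int|v|^2=\mathcal E_{G_a}(P)$ for
$$G_a=\rho_a*\rho_a*\frac{|z|^{-m}}{m|S^{n-1}|}.$$
This kernel is $O(a^{-m})$ for $|z|\le a$ and equals the unmollified kernel for $|z|\ge a$. Also $J(x):J(y)=2+O(|x-y|)$ and $|S^{m-1}|/(m|S^{n-1}|)=1/(2\pi)$. Integration in polar coordinates gives $\mathcal E_{G_a}(P)=\frac1{4\pi}|P|\,|\log a|+O(1)$. Since $\int\operatorname{tr}R\,dx=O(\varepsilon|\log\varepsilon|)$, evaluating at $t=0$ proves part (c). ∎

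## 6. Proof of Theorem 2

Put $P=F_\varepsilon(t,M)$, $v=\rho_\varepsilon*v_P$ and $d=u_\varepsilon-v$. Then $d$ is divergence-free and $|d|\le C/\varepsilon$.

By Alexander duality, a meridian generates the first homology of the exterior of the tube. There $d$ is irrotational and has zero circulation, so $d=\nabla\varphi$. On the hypersurface at distance $2\varepsilon$ from $P$, intrinsic and Euclidean distances are comparable uniformly in $\varepsilon$, as tubular coordinates show. Thus $\varphi$ is $(C/\varepsilon)$-Lipschitz on that hypersurface. Redefine $\varphi$ inside the $2\varepsilon$-tube as a Lipschitz extension with the same constant.

The field $d-\nabla\varphi$ is now $O(1/\varepsilon)$ and is supported in a set of volume $O(\varepsilon^2)$. Since $d=\mathbb P(d-\nabla\varphi)$, we obtain
$$\|d\|_{L^2}\le C,\qquad\Big|\int d\cdot\phi\,dx\Big|\le C\varepsilon\|\phi\|_\infty$$
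for every divergence-free test field $\phi$. As computed above, $\|v\|_{L^2}^2=O(\eta^{-1})$. Therefore $\eta\|u_\varepsilon\otimes u_\varepsilon-v\otimes v\|_{L^1}\to0$. For divergence-free $\phi\in C_c^\infty((0,T)\times\mathbb R^n)$, the weak form of (2) gives
$$\iint\big(v\cdot\partial_t\phi+\eta\,v\otimes v:D\phi\big)\,dx\,dt\to0.$$

By (4), the first term converges to $\int_0^T\!\int_{F(t,M)}J\partial_tF\cdot\phi\,d\sigma\,dt$. By (3) and the bound $|v|\le C/\varepsilon$,
$$\eta\int v\otimes v:D\phi\,dx=-\eta\int\omega(v)v\cdot\phi\,dx=-\eta\int_PJ(\rho_\varepsilon*v)\cdot\phi\,d\sigma+O(\eta).$$
By (6), $\eta\,\rho_\varepsilon*v=JH+O(\eta)$ on $P$. Hence
$$\int_0^T\!\!\int_{F(t,M)}J(\partial_tF-JH)\cdot\phi\,d\sigma\,dt=0.$$

Let $c$ be any smooth normal field with compact support in time, and let $\pi$ be the nearest-point projection onto $F(t,M)$. Take $\phi=\operatorname{div}\Omega$, where $\Omega$ is the skew matrix $\big(c(\pi x)\cdot(x-\pi x)\big)J(\pi x)$, cut off away from the membrane. Then $\phi$ is divergence-free and equals $Jc$ on the membrane. Since $c$ is arbitrary, $N\partial_tF=JH$. ∎

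## References

1. D. Benedetto, E. Caglioti, C. Marchioro, *On the motion of a vortex ring with a sharply concentrated vorticity*, Math. Methods Appl. Sci. 23 (2000).
2. J. Dávila, M. del Pino, M. Musso, J. Wei, *Travelling helices and the vortex filament conjecture in the incompressible Euler equations*, arXiv:2007.00606.
3. J. Dekeyser, J. Van Schaftingen, *Vortex motion for the lake equations*, Comm. Math. Phys. 375 (2020).
4. C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
5. M. del Pino, R. Juneman, M. Musso, J. Wei, *On the vortex filament conjecture for the Gross–Pitaevskii equation*, arXiv:2609.13078.
6. M. Donati, C. Lacave, E. Miot, *Dynamics of helical vortex filaments in non viscous incompressible flows*, preprint (2024).
7. L. E. Fraenkel, *On steady vortex rings of small cross-section in an ideal fluid*, Proc. Roy. Soc. London A 316 (1970).
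8. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
9. F. Gancedo, A. Hidalgo-Torné, F. Mengual, *Dissipative Euler flows originating from circular vortex filaments*, arXiv:2404.04250.
10. P. Isett, *Hölder Continuous Euler Flows in Three Dimensions with Compact Support in Time*, Ann. of Math. Studies 196, 2017.
11. P. Isett, S.-J. Oh, *On nonperiodic Euler flows with Hölder regularity*, Arch. Ration. Mech. Anal. 221 (2016).
12. P. Isett, V. Vicol, *Hölder continuous solutions of active scalar equations*, Ann. PDE 1 (2015).
13. R. L. Jerrard, C. Seis, *On the vortex filament conjecture for Euler flows*, Arch. Ration. Mech. Anal. 224 (2017); arXiv:1603.00227.
14. T. Kato, *On nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Phys. Théor. 46 (1987).
15. B. Khesin, *Symplectic structures and dynamics on vortex membranes*, arXiv:1201.5914.
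16. B. Khesin, C. Yang, *Higher-dimensional Euler fluids and Hasimoto transform: counterexamples and generalizations*, arXiv:1902.08834.
17. B. N. Shashikanth, *Vortex dynamics in $\mathbb R^4$*, arXiv:1110.2717.
18. C. Song, *Local existence and uniqueness of skew mean curvature flow*, J. Reine Angew. Math. 776 (2021).
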